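\documentclass[a4paper, final]{amsart}

\usepackage{amssymb,amsmath,amsfonts,amsthm}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\var}{var}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Quantum diffusion in fractional noise]{Quantum diffusion for the Anderson model driven by fractional noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the lattice Schr\"odinger equation
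$$
i\frac{\partial}{\partial t}\psi(t,x)=\kappa\sum_{y\sim x}\psi(t,y)+\psi(t,x)\frac{\partial}{\partial t}\bigl(\lambda W(t,x)+B(t,x)\bigr),\qquad x\in\Z^d,
$$
where the $W(\cdot,x)$ are independent fractional Brownian motions with Hurst parameter $H$. The background $B$ is an independent field with stationary increments, which may be rough, unbounded and without any mixing in time. For every dimension, every $H\in(0,1)$ and all $\kappa,\lambda>0$, we prove that the wave packet spreads diffusively. Without any averaging, the rescaled position distribution converges in probability to a nondegenerate Gaussian law, and the second moments converge as well. For a bounded static background potential, the diffusion matrix is asymptotic to $4\kappa^2\Gamma(1+\frac1{2H})\lambda^{-1/H}$ times the identity as $\lambda\to\infty$. The proof starts from a Feynman--Kac formula over piecewise constant paths and needs neither a Markov property nor summable time correlations.
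\end{abstract}

\maketitle

\section{Introduction}

The Anderson model describes a quantum particle that hops on $\Z^d$ in a random potential. When the potential varies in time, the wave function solves
\begin{equation}\label{SE}
i\frac{\partial}{\partial t}\psi(t,x)=\kappa A\psi(t,x)+\psi(t,x)\frac{\partial}{\partial t}\Theta(t,x),\qquad \psi(0,\cdot)=\psi_0\in\ell^2(\Z^d).
\end{equation}
Here $\kappa>0$, $Af(x)=\sum_{y\sim x}f(y)$ is the sum over nearest neighbors, and $\frac{\partial}{\partial t}\Theta$ is the real potential.

A static potential can trap the particle forever. Random fluctuations in time are expected to destroy the interference behind this effect, and to make diffusion the universal behavior in every dimension; see Kang and Schenker \cite{KS} and the introductions of \cite{S,STZ}. The proofs in these papers require a Markovian potential that forgets its past exponentially fast. They leave open what happens for noise with a power-law spectrum, which has no correlation time.

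We answer this question for fractional noise. Let
$$
\Theta(t,x)=\lambda W(t,x)+B(t,x),
$$
where $\lambda>0$, the $W(\cdot,x)$ are independent fractional Brownian motions (fBM) of Hurst parameter $H\in(0,1)$, and $B$ is independent of $W$. The potential is then a Schwartz distribution with spectral density at least $c|\omega|^{1-2H}$. For $H>1/2$ the correlations of the noise are not integrable. We define the solution of \eqref{SE} by
\begin{equation}\label{FK}
\psi(t,x)=e^{2d\kappa t}\,\E^x\Bigl[(-i)^{N(t)}\psi_0(X(t))\exp\Bigl(-i\int_0^t\Theta\bigl(\dd s,X(t-s)\bigr)\Bigr)\Bigr],
\end{equation}
where $X$ is a simple random walk of jump rate $2d\kappa$ started at $x$, and $N(t)$ counts its jumps. The integral is the sum of the increments of $\Theta$ over the intervals on which the walk rests. By Lemma \ref{propagator}, \eqref{FK} is the limit of the classical solutions along any smooth approximation of $\Theta$.

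The background $B$ may be quite general. Write $\Av_R$ for the average of a field over the cube $x+\{-R,\dots,R\}^d$.

\begin{dfn}
A stationary field $Z=(Z_x)_{x\in\Z^d}\geq0$ is \emph{tame} if for each integer $p\geq1$ there is $L<\infty$ such that $\|(\Av_R(Z^p)_0-L)_+\|_{L^2(\mathbb P)}=O(R^{-N})$ for every $N$.

A \emph{background} is a field $B(t,x)$, continuous in $t\in\R$ and zero at $t=0$, with the following properties. The law of its time increments is invariant under shifts in time and space, and is ergodic under shifts in space. For some $\gamma>0$, the field $\sup_{0<t\leq1}t^{-\gamma}|B(t,x)|$ is tame.
\end{dfn}

One example is $B(t,x)=tv(x)$ with $v$ any bounded ergodic potential, such as a random or quasi-periodic one. By Lemma \ref{tame}, $v$ may also be i.i.d.\ Gaussian, and $B$ may be a fractional noise with long-range correlations in space. We assume no ergodicity in time.

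\begin{thm}\label{main}
Let $d\geq1$, $H\in(0,1)$ and $\kappa,\lambda>0$, and let $B$ be a background. There is a deterministic positive definite matrix $D$ such that the following hold.
\begin{enumerate}
\item[(i)] If $\|\psi_0\|=1$ and $\phi:\R^d\to\R$ is bounded and continuous, then as $t\to\infty$
$$
\sum_x\phi\bigl(x/\sqrt t\bigr)|\psi(t,x)|^2\longrightarrow\int\phi\,\dd\mathcal N(0,D)\qquad\text{in probability}.
$$
\item[(ii)] If in addition $\psi_0$ has finite support, then for every $k\in\R^d$
$$
\frac1t\sum_x(k\cdot x)^2|\psi(t,x)|^2\longrightarrow k\cdot Dk\qquad\text{in }L^1(\mathbb P).
$$
\item[(iii)] For $\kappa,\lambda\leq1$ we have $c\kappa^2\lambda^2\leq D\leq C\lambda^{-2}$, where $c,C>0$ depend only on $d$, $H$ and the law of $B$.
\end{enumerate}
\end{thm}

So the Hurst parameter does not affect the exponent of spreading. It does govern the rate of spreading when the noise is strong.

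\begin{thm}\label{strong}
Let $B(t,x)=tv(x)$ with $v$ bounded, stationary and ergodic. Then
$$
\lim_{\lambda\to\infty}\lambda^{1/H}D=4\kappa^2\,\Gamma\Bigl(1+\frac1{2H}\Bigr)\,\mathrm{Id}.
$$
\end{thm}

For $H=1/2$ and $B=0$, the mean density matrix obeys a closed equation, and diffusion goes back to Ovchinnikov and Erikhman \cite{OE}. For bounded Markov potentials with a spectral gap, Tcheremchantsev \cite{Tch} used a formula of Pillet \cite{Pillet} to obtain diffusive bounds up to logarithms. Kang and Schenker \cite{KS} proved the central limit theorem for $\E|\psi(t,x)|^2$, and higher moments were treated in \cite{MS}. Schenker \cite{S} added an i.i.d.\ static potential, and Schenker, Tilocco and Zhang \cite{STZ} a periodic one. These are the results closest to ours, and the two powers of $\lambda$ in (iii) are those found there for localized and for ballistic backgrounds. Schenker \cite{S} conjectured for his model that the limit theorem holds almost surely, without averaging. Part (i) is a self-averaging statement for fractional noise, but only in probability with respect to $(W,B)$. De Roeck and Kupiainen \cite{DK} proved diffusion in a non-Markovian quantum bath, for $d\geq3$, small coupling and integrable correlations. We know of no earlier proof of diffusion for \eqref{SE} with $H\neq1/2$, even in the mean and with $B=0$. The constant in Theorem \ref{strong} is the one suggested by the incoherent hopping approximation of Amir, Lahini and Perets \cite{ALP}.

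Our starting point is the idea with which Kalbasi and Mountford \cite{KM} treated the parabolic Anderson model for all $H$ at once. A lattice path is locally constant, so it meets the noise through finitely many increments, and estimates can be expressed through its number of jumps. In \eqref{FK} the increments are phases. Counting jumps therefore bounds the propagation in a way that does not depend on the noise at all. (Poisson representations of Schr\"odinger evolutions are older, see \cite{CHRSS}.) We also adapt the calm periods of \cite{KM}. Here they are intervals on which the phases near a site hardly move.

We condition on all the randomness except for a family of independent signs, each of which acts on a short time interval. Flipping a sign during a calm period yields a coercivity estimate. This estimate is degenerate, because rapidly turning phases suppress hopping. We then build a corrector by the method of Kipnis and Varadhan \cite{KV,KLO}, in an algebra of operators. Classical counterparts of this step, for time-dependent and for degenerate coefficients, are in \cite{LOY,BR}.

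The sections are arranged as follows.\\
Section \ref{prelim} contains the facts we need on the propagator, covariant operators and tame fields.\\
In Section \ref{setting} we split the noise and reduce Theorem \ref{main} to the convergence of three expressions $m_\eta$, $V_{1,\varepsilon}$ and $V_{2,\varepsilon}$.\\
Section \ref{rate} proves the coercivity estimate.\\
Sections \ref{secm}, \ref{secV1} and \ref{secV2} treat the three expressions, and Section \ref{secstrong} proves Theorem \ref{strong}.

\section{Preliminaries}\label{prelim}

We write $|x|$ for the $\ell^1$ norm on $\Z^d$, $E_{xy}$ for the matrix units on $\ell^2(\Z^d)$, and $\Pi_x=E_{xx}$. Functions on $\Z^d$ are identified with diagonal operators. The diagonal and off-diagonal parts of $F$ are $F^{\rm d}$ and $F^{\rm o}$, and $\|\cdot\|_{\HS}$ is the Hilbert--Schmidt norm. Let
$$
\tn G:=\sum_ze^{|z|}\sup_y|G(y+z,y)|,\qquad |K|_x:=\sum_{y,z}e^{|y-x|+|z-x|}|K(y,z)|.
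$$
The norm $\tn\cdot$ is submultiplicative, is invariant under adjoints, and dominates the operator norm. Both $|GK|_x$ and $|KG|_x$ are at most $\tn G\,|K|_x$.

Let $\Theta(\cdot,x)$ be arbitrary continuous functions vanishing at $0$. The operators $A_t:=e^{i\Theta(t)}Ae^{-i\Theta(t)}$ are self-adjoint, uniformly bounded and strongly continuous in $t$. Let $\tilde U_{t,s}$ be the unitary propagator of $i\dot\phi=\kappa A_t\phi$, and put
$$
U_{t,s}:=e^{-i\Theta(t)}\tilde U_{t,s}e^{i\Theta(s)}.
$$

\begin{lem}\label{propagator}
The function $U_{t,0}\psi_0$ is given by \eqref{FK}. It solves \eqref{SE} when $\Theta$ is smooth in $t$, and it is continuous in $\ell^2$ under pointwise convergence of $\Theta$. The operator $U_{t,s}$ depends only on the increments of $\Theta$ in $[s,t]$, and
\begin{equation}\label{local}
|U_{t,s}(y,x)|\leq e^{\kappa(t-s)A}(y,x),\qquad \tn{\tilde U_{t,s}-1}\leq e^{2de\kappa(t-s)}-1.
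\end{equation}
If $g$ is a function on $\Z^d$ with bounded discrete gradient, then
\begin{equation}\label{current}
U_{t,0}^*\,g\,U_{t,0}-g=i\kappa\int_0^tU_{s,0}^*[A,g]U_{s,0}\,\dd s.
\end{equation}
\end{lem}
\begin{proof}
Expand $\tilde U_{t,s}$ in its Dyson series. With $t_0=s$ and $t_{n+1}=t$, the entry $U_{t,s}(y,x)$ equals
$$
\sum_{n\geq0}(-i\kappa)^n\!\!\sum_{x=x_0\sim\dots\sim x_n=y}\int_{t_0<\dots<t_{n+1}}\!\!e^{-i\sum_{l=0}^n(\Theta(t_{l+1},x_l)-\Theta(t_l,x_l))}\,\dd t_1\cdots\dd t_n.
$$
A path of the walk with $n$ jumps has density $\kappa^ne^{-2d\kappa(t-s)}$, which gives \eqref{FK}. Bounding the exponential by $1$ gives \eqref{local}. Dominated convergence gives continuity of the entries, and unitarity upgrades it to continuity in $\ell^2$. For smooth $\Theta$, equation \eqref{SE} follows by differentiation. For \eqref{current}, differentiate $\tilde U_{s,0}^*g\tilde U_{s,0}=U_{s,0}^*gU_{s,0}$.
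\end{proof}

A random operator is \emph{covariant} if a spatial shift of the randomness shifts both indices of its matrix. The essentially bounded covariant operators form a von Neumann algebra $\cM$ with the faithful normal trace $\tau(F):=\E F(0,0)$; see \cite{BES}. We write $\|F\|$ for the essential supremum of the operator norm. We use the spaces $L^1$ and $L^2$ of this trace \cite{Nelson}, in which $\cM$ is dense. Their norms are $\|F\|_p=\tau(|F|^p)^{1/p}$, and $\langle F,G\rangle=\tau(F^*G)$. They satisfy
\begin{gather*}
\|F\|_2^2=\E\|F\delta_0\|^2,\qquad \|F\|_1\leq\|F\|_2,\qquad \|FG\|_1\leq\|F\|_2\|G\|_2,\\
\|GFG'\|_p\leq\|G\|\,\|F\|_p\|G'\|,\qquad \E|F(x,y)|^p\leq\|F\|_p^p.
\end{gather*}
Conditional expectations of operators are taken entrywise.

Fix $k\in\R^d$, and let $Q$ be multiplication by $k\cdot x$. The map $F\mapsto e^{isQ}Fe^{-isQ}$ is a trace-preserving automorphism of $\cM$, and it is strongly continuous in $s$ on $L^2$. We may therefore put $\|Fe^{isQ}\|_p:=\|F\|_p$, and the inequalities above remain true for operators of this form. If $F,F'\in\cM$ are self-adjoint, then $e^{is(Q+F)}e^{-isQ}\in\cM$, and Duhamel's formula gives
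\begin{equation}\label{duhamel}
\|e^{is(Q+F)}-e^{is(Q+F')}\|_p\leq|s|\,\|F-F'\|_p.
\end{equation}
The same holds for the operator norm.

\begin{lem}\label{tame}
Tame fields have all moments. Tameness is preserved by sums, powers, domination, and convex combinations of translates. Bounded fields are tame, and so are i.i.d.\ fields with all moments.

If $B$ is centered Gaussian with covariance $\E[W(t,0)W(s,0)]\rho(x-y)$, where $|\rho(x)|\leq C(1+|x|)^{-a}$ for some $a>0$, then $B$ is a background.
\end{lem}
\begin{proof}
The first assertions follow from the inequalities of Jensen and Minkowski. For an i.i.d.\ field take $L=\E Z_0^p+1$. Then $(\Av_RZ^p-L)_+\leq|\Av_RZ^p-\E Z_0^p|^q$ for every $q\geq1$, and the right side has $L^2$ norm $O(R^{-dq/2})$.

The Gaussian field is mixing in space. Let $Z_x$ be the supremum in the definition of a background, with $\gamma<H$. For $p\geq2$, $(\Av_RZ^p)_0^{1/p}$ is a seminorm of $B$ whose mean is bounded in $R$. On the unit ball of the Cameron--Martin space we have $Z_x^2\leq\rho(0)$ and $\sum_{|x|_\infty\leq R}Z_x^2\leq\sum_{|x|_\infty\leq2R}|\rho(x)|$. So on that ball the seminorm is at most $CR^{-c}$ for some $c>0$. The Gaussian concentration inequality \cite{LT} now gives tameness.
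\end{proof}

In particular, Theorem \ref{main} covers fractional noise with any such spatial covariance $\rho$, provided that $\rho-\lambda^2\delta_0$ is positive definite for some $\lambda>0$.

\section{Setting}\label{setting}

The substitution $t\mapsto ct$ with $c\leq1$ replaces $(\kappa,\lambda)$ by $(c\kappa,c^H\lambda)$, and it turns a background into a background. So we assume from now on that $\kappa,\lambda\leq1$. We cut time into blocks of a length $T\in(0,1]$, which will be chosen in Section \ref{rate} and depends only on $d$.

Let $I_j:=(T/(j+1),T/j)$ for $j\geq1$. Fix a nonzero $\varphi\in C_c^\infty(0,1)$ with $0\leq\varphi\leq1$, and set
$$
\varphi_j(t):=c_0|I_j|^2\varphi\Bigl(\frac{t-T/(j+1)}{|I_j|}\Bigr).
$$
Thus $\varphi_j$ is supported in $I_j$, $0\leq\varphi_j\leq c_0j^{-4}$, and $\int\varphi_j\geq c(T,c_0)j^{-6}$.

\begin{lem}\label{split}
If $c_0>0$ is small enough, the field $W$ can be realized as
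$$
W(t,x)=W^0(t,x)+\sum_{n\in\Z}\sum_{j\geq1}\zeta_{n,j,x}\,\varphi_j(t-nT).
$$
Here the $\zeta_{n,j,x}$ are independent standard Gaussian variables, and the $W^0(\cdot,x)$ are i.i.d.\ continuous centered Gaussian processes independent of $\zeta$. The increments of $W^0$ are stationary under the shift by $T$, and $\E|W^0(t,x)-W^0(s,x)|^2\leq|t-s|^{2H}$.
\end{lem}
\begin{proof}
Let $\mu$ be a finitely supported signed measure on $\R$ of total mass zero. By the spectral representation of fBM,
$$
\var\int W(t,0)\,\mu(\dd t)=c_H\int\frac{|\hat\mu(\omega)|^2}{|\omega|^{1+2H}}\,\dd\omega\geq c_H\int\frac{|\hat\mu(\omega)|^2}{(1+\omega^2)^2}\,\dd\omega.
$$
The last integral is the squared norm of $\mu$ in the dual of the Sobolev space $W^{2,2}(\R)$. The functions $\varphi_j(\cdot-nT)$ have disjoint supports, so they are orthogonal in $W^{2,2}$, and their norms are at most $Cc_0$. By Bessel's inequality, for small $c_0$,
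$$
\sum_{n,j}\Bigl(\int\varphi_j(t-nT)\,\mu(\dd t)\Bigr)^2\leq\var\int W(t,0)\,\mu(\dd t).
$$
Both processes vanish at $0$, so the restriction on the mass of $\mu$ can be dropped. The difference of the two covariances is therefore a covariance, and we take it as that of $W^0$. Continuity follows from Kolmogorov's criterion.
\end{proof}

Let $\xi_{n,j,x}$ be the sign of $\zeta_{n,j,x}$, and put
$$
\cG=\cF_0:=\sigma\bigl(B,W^0,|\zeta|\bigr),\qquad \cF_n:=\cG\vee\sigma(\xi_{l,j,x}:0\leq l<n).
$$
The signs are independent fair coins, independent of $\cG$. Note that $\Theta(T,\cdot)$ is $\cG$-measurable. Spatial shifts act ergodically, because they act on the product of an ergodic system and an i.i.d.\ field. Let $\theta$ be the shift of all increments by time $T$. It preserves $\mathbb P$ and $\cG$. We write $\cM_0$ for the $\cG$-measurable part of $\cM$.

With $U:=U_{T,0}$ and $U_n:=U_{nT,0}$, define
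$$
\alpha G:=U^*(G\circ\theta)U,\qquad \nabla G:=\alpha G-G,\qquad PG:=\E[\alpha G\,|\,\cG].
$$
Then $\alpha^nG=U_n^*(G\circ\theta^n)U_n$. The map $\alpha$ is multiplicative and preserves all the norms of Section \ref{prelim} that are defined by $\tau$, also on operators of the form $Fe^{isQ}$. If $G$ does not depend on the signs of negative blocks, then
\begin{equation}\label{tower}
\E[\alpha^jG\,|\,\cF_{i+j}]=\alpha^j\,\E[G\,|\,\cF_i],\qquad i,j\geq0.
\end{equation}
Call $G$ a \emph{martingale increment} if it is $\cF_1$-measurable and $\E[G\,|\,\cG]=0$. In that case the entries of the $\alpha^jG$ are martingale differences, so the $\alpha^jG$ are orthogonal. For $G\in\cM_0$ we have
\begin{equation}\label{dirichlet}
\|\nabla G\|_2^2=2\operatorname{Re}\langle G,G-PG\rangle,\qquad \|\alpha G-PG\|_2\leq\|\nabla G\|_2.
\end{equation}

By \eqref{current}, $\alpha Q=Q+Y$, where
\begin{equation}\label{Y}
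Y:=i\kappa\int_0^TU_{s,0}^*[A,Q]U_{s,0}\,\dd s\in\cM.
\end{equation}
Let $b:=\E[Y\,|\,\cG]$. For $0<\eta\leq1$ let $f_\eta:=\sum_{j\geq0}(1+\eta)^{-j-1}P^jb$. This is a self-adjoint element of $\cM_0$, and
\begin{equation}\label{resolvent}
(1+\eta)f_\eta-Pf_\eta=b,\qquad \|f_\eta\|\leq\|b\|/\eta.
\end{equation}
Consequently
\begin{equation}\label{meta}
m_\eta:=Y+\nabla f_\eta-\eta f_\eta=\alpha(Q+f_\eta)-\E[\alpha(Q+f_\eta)\,|\,\cG]
\end{equation}
is a martingale increment. Proposition \ref{propm} below shows that
\begin{equation}\label{KV}
\sqrt\eta\,\|f_\eta\|_2\to0\quad\text{and}\quad m_\eta\to m\text{ in }L^2\qquad\text{as }\eta\downarrow0.
\end{equation}
The limit $m$ is linear in $k$, so we can define a symmetric matrix $D$ by
$$
\sigma^2:=\|m\|_2^2=T\,k\cdot Dk.
$$

For large $t$ put $\varepsilon=t^{-1/2}$, $n=\lfloor t/T\rfloor$ and $q=1-\varepsilon^2\sigma^2/2$, and let
$$
V_{1,\varepsilon}:=\varepsilon\sum_{j<n}q^{n-1-j}\alpha^j\bigl(me^{i\varepsilon Q}\bigr),\qquad
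V_{2,\varepsilon}:=\varepsilon^2\sum_{j<n}q^{n-1-j}\alpha^j\bigl((m^2-\sigma^2)e^{i\varepsilon Q}\bigr).
$$

\begin{lem}\label{expansion}
Assume \eqref{KV}. Then, as $t\to\infty$,
$$
\bigl\|U_{t,0}^*e^{i\varepsilon Q}U_{t,0}-q^ne^{i\varepsilon Q}-iV_{1,\varepsilon}+\tfrac12V_{2,\varepsilon}\bigr\|_1\longrightarrow0.
$$
\end{lem}
\begin{proof}
Take $\eta=\varepsilon^2$ and $S=Q+f_\eta$, so that $\alpha S=S+m_\eta+\eta f_\eta$. By \eqref{duhamel} and \eqref{KV}, $\alpha(e^{i\varepsilon S})$ differs from $e^{i\varepsilon(S+m_\eta)}$ by $o(\varepsilon^2)$ in $L^1$. Applying Duhamel's formula twice, we get
$$
e^{i\varepsilon(S+m_\eta)}=e^{i\varepsilon S}+i\varepsilon\hat m-\int_0^\varepsilon\!\!\int_0^se^{ir(S+m_\eta)}m_\eta e^{i(s-r)S}m_\eta e^{i(\varepsilon-s)S}\,\dd r\,\dd s,
$$
where $\hat m:=\varepsilon^{-1}\int_0^\varepsilon e^{isS}m_\eta e^{i(\varepsilon-s)S}\,\dd s$. Since $S$ is $\cG$-measurable, $\hat m$ is a martingale increment.

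For $0\leq s\leq\varepsilon$, each of $e^{isS}$ and $e^{is(S+m_\eta)}$ has the form $Ze^{isQ}$, with $Z\in\cM$ unitary and
$$
\|Z-1\|_2\leq\varepsilon(\|f_\eta\|_2+\|m_\eta\|_2)\to0.
$$
For such $Z$, both $Zm$ and $mZ$ tend to $m$ in $L^2$, as one sees by approximating $m$ with bounded operators. Also $e^{isQ}me^{-isQ}\to m$ in $L^2$. Hence $\|\hat m-me^{i\varepsilon Q}\|_2\to0$, and the integrand of the double integral is $m^2e^{i\varepsilon Q}+o(1)$ in $L^1$, uniformly in $r$ and $s$. It follows that
$$
\alpha(e^{i\varepsilon S})-qe^{i\varepsilon S}=i\varepsilon\hat m-\tfrac12\varepsilon^2(m^2-\sigma^2)e^{i\varepsilon Q}+o(\varepsilon^2)\qquad\text{in }L^1.
$$
Apply $q^{n-1-j}\alpha^j$ and sum over $j<n$. The left side telescopes to $\alpha^n(e^{i\varepsilon S})-q^ne^{i\varepsilon S}$, and there $S$ can be replaced by $Q$ at a cost $o(1)$. By orthogonality, replacing $\hat m$ by $me^{i\varepsilon Q}$ costs at most $\varepsilon\sqrt n\,\|\hat m-me^{i\varepsilon Q}\|_2=o(1)$. Finally, $U_{t,0}^*QU_{t,0}-\alpha^nQ$ is bounded uniformly in $t$ by \eqref{current}. So $\alpha^n(e^{i\varepsilon Q})$ can be replaced by $U_{t,0}^*e^{i\varepsilon Q}U_{t,0}$.
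\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, given Propositions \ref{propm}, \ref{propV1} and \ref{propV2}]
Part (iii) and the positivity of $D$ are contained in Proposition \ref{propm}. By the other two propositions, the entries of $V_{1,\varepsilon}$ and $V_{2,\varepsilon}$ tend to zero in $L^1(\mathbb P)$. Since $q^n\to e^{-k\cdot Dk/2}$, Lemma \ref{expansion} gives
$$
\sum_xe^{ik\cdot x/\sqrt t}|\psi(t,x)|^2=\langle\psi_0,U_{t,0}^*e^{i\varepsilon Q}U_{t,0}\psi_0\rangle\longrightarrow e^{-k\cdot Dk/2}\qquad\text{in }L^1(\mathbb P).
$$
This holds first for finitely supported unit vectors $\psi_0$, and then for all unit vectors by unitarity. Fourier inversion yields (i) for $\phi\in C_c^\infty$. The limit is a probability measure, so (i) extends to bounded continuous $\phi$.

For (ii), let $Y_n:=\alpha^nQ-Q=\sum_{j<n}\alpha^jY$ and $M_n:=\sum_{j<n}\alpha^jm$. Using \eqref{meta} with $\eta=1/n$, we find
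\begin{equation}\label{martapprox}
\|Y_n-M_n\|_2\leq\sqrt n\,\|m_\eta-m\|_2+3\|f_\eta\|_2=o(\sqrt n).
\end{equation}
Thus $\|Y_n^2-M_n^2\|_1=o(n)$. By \eqref{tower} and Proposition \ref{propV2},
$$
\tfrac1n\E M_n^2(x,y)=\tfrac1n\sum_{j<n}\E\,\alpha^j(m^2)(x,y)\longrightarrow\sigma^2\delta_x(y).
$$
Since $\|Q\psi(t)\|=\|Y_n\psi_0\|+O(1)$, the variable $Z_t:=\|Q\psi(t)\|^2/t$ satisfies $\E Z_t\to k\cdot Dk$. Applying (i) to truncations of $(k\cdot x)^2$ shows that $\E(k\cdot Dk-Z_t)_+\to0$. These two limits together give convergence in $L^1(\mathbb P)$.
\end{proof}

\section{Dissipation rate}\label{rate}

We measure how far an operator $F$ is from a scalar near $x$ by
$$
a_x(F):=\|[\Pi_x,F]\|_{\HS}+\sum_{y\sim x}|F(y,y)-F(x,x)|,\qquad \tilde a_x(F):=\sum_ue^{-|u-x|}a_u(F).
$$
These quantities do not change when $F$ is conjugated by a diagonal unitary. In this section we show that they are controlled by the fluctuations that the signs produce during one block.

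\begin{prop}\label{coercive}
There are $T=T(d)$ and a tame field $w\geq1$, not depending on $\kappa$ and $\lambda$, such that for all $k\in\R^d$, $G\in\cM_0$ and $S=Q+G$,
\begin{equation}\label{coer1}
\E\bigl[\tilde a_0(S)^2/w_0^2\bigr]\leq(\kappa\lambda)^{-2}\,\bigl\|\alpha S-\E[\alpha S\,|\,\cG]\bigr\|_2^2.
\end{equation}
In particular, by \eqref{dirichlet},
\begin{equation}\label{coer2}
\E\bigl[\tilde a_0(G)^2/w_0^2\bigr]\leq(\kappa\lambda)^{-2}\|\nabla G\|_2^2.
\end{equation}
\end{prop}

Summing along a geodesic from $x$ to $y$ gives
\begin{equation}\label{geodesic}
a_y(F)+|F(y,y)-F(x,x)|\leq e^{|y-x|}\tilde a_x(F).
\end{equation}
We also have $\|[E_{yz},F]\|_{\HS}\leq a_y(F)+a_z(F)+|F(y,y)-F(z,z)|$. Therefore
\begin{equation}\label{commutator}
\|[K,F]\|_{\HS}\leq2|K|_x\,\tilde a_x(F)\qquad\text{for every matrix }K.
\end{equation}
The next lemma is a converse for a special family of matrices.

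\begin{lem}\label{algebra}
For each $x$, let $C_x$ be a self-adjoint matrix supported on the edges at $x$, with $\frac12\leq|C_x(x,y)|\leq1$ for $y\sim x$. Then
$$
a_x(F)\leq C(d)\sum_{|u-x|\leq3}\|[C_u,F]\|_{\HS}.
$$
\end{lem}
\begin{proof}
Let $z=x+2e_1$. The sites $x$ and $z$ are not neighbors, and $u=x+e_1$ is their only common neighbor. Hence $C_xC_z=C_x(x,u)C_z(u,z)E_{xz}$. It follows that $C_xC_z^2C_x=c\,\Pi_x$ with $\frac1{16}\leq c\leq1$, and the Leibniz rule bounds $\|[\Pi_x,F]\|_{\HS}$. For $y\sim x$ we have $\Pi_xC_x\Pi_y=C_x(x,y)E_{xy}$, so the Leibniz rule also bounds $\|[E_{xy},F]\|_{\HS}$. The $(x,y)$ entry of this last commutator is $F(y,y)-F(x,x)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{coercive}]\ \\
\textbf{Step I: Calm periods.}
We may assume that the exponent $\gamma$ of the background is less than $H$. Put
$$
\Lambda_x:=\sup_{0<t\leq T}t^{-\gamma}\Bigl(|B(t,x)|+|W^0(t,x)|+\sum_j|\zeta_{0,j,x}|\varphi_j(t)\Bigr).
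$$
The last two terms contribute i.i.d.\ fields with all moments, by Kolmogorov's criterion and the bound $t^{-\gamma}\varphi_j(t)\leq Cj^{-3}$. So $\Lambda$ is tame. Whatever the signs are, $|\Theta(t,x)|\leq\Lambda_xt^\gamma$ on $[0,T]$.

Let $j_x$ be the smallest $j\geq1$ such that
$$
j^\gamma\geq2\max_{|y-x|\leq1}\Lambda_y\qquad\text{and}\qquad|\zeta_{0,j,x}|\geq1.
$$
It is $\cG$-measurable. We call $I_{j_x}$ the calm period of $x$. On it, $|\Theta(t,y)|\leq\frac12$ for $|y-x|\leq1$.

Let $N_x$ be the smallest $N\geq1$ such that every interval $[n,2n]$ with $n\geq N$ contains an index $j$ with $|\zeta_{0,j,x}|\geq1$. The $N_x$ are i.i.d.\ with exponential tails, and
$$
j_x\leq2N_x+2+2\bigl(2\max_{|y-x|\leq1}\Lambda_y\bigr)^{1/\gamma}.
$$
Hence the field $(j_x)$ is tame.

\smallskip\noindent
\textbf{Step II: Flipping one sign.}
In this step the constants $C$ depend only on $d$. Put
$$
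F:=e^{i\Theta(T)}(S\circ\theta)e^{-i\Theta(T)},\qquad \tilde U:=\tilde U_{T,0},\qquad \Xi:=\alpha S-Q=\tilde U^*F\tilde U-Q.
$$
The operator $F$ is $\cG$-measurable, and $a_x(F)=a_x(S)\circ\theta$. Fix $x$. A superscript $\pm$ indicates that the sign $\xi_{0,j_x,x}$ has been set to $\pm1$. Let
$$
\phi(s):=\Theta^+(s,x)-\Theta^-(s,x)=2\lambda|\zeta_{0,j_x,x}|\varphi_{j_x}(s)\geq0,\qquad \nu_x:=\kappa\int_0^T\phi(s)\,\dd s.
$$
The self-adjoint matrix $J:=\kappa\int_0^T(A_s^+-A_s^-)\,\dd s$ is supported on the edges at $x$. For $y\sim x$,
\begin{equation}\label{Jentry}
J(x,y)=i\kappa\int_0^T\phi(s)\int_0^1e^{i(\Theta^-(s,x)+u\phi(s)-\Theta(s,y))}\,\dd u\,\dd s.
\end{equation}
On the calm period the exponent has modulus at most $1$, and $\cos1>\frac12$. So $\operatorname{Im}J(x,y)\geq\nu_x/2$ and $|J(x,y)|\leq\nu_x$. The matrices $C_x:=\E[J\,|\,\cG]/\nu_x$ therefore satisfy the hypothesis of Lemma \ref{algebra}.

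By Duhamel's formula,
$$
K:=\tilde U^+(\tilde U^-)^*-1=-i\kappa\int_0^T\tilde U^+_{T,s}(A_s^+-A_s^-)(\tilde U^-_{T,s})^*\,\dd s.
$$
We have $|A_s^+-A_s^-|_x\leq C\phi(s)$, and $\tn{\tilde U^\pm_{T,s}-1}\leq CT$ by \eqref{local}. This is where it matters that \eqref{local} does not involve the noise. We obtain $|J|_x\leq C\nu_x$ and $|K+iJ|_x\leq CT\nu_x$. Since $\Xi^+-\Xi^-=(\tilde U^+)^*[F,K]\tilde U^-$, inequality \eqref{commutator} gives
$$
\bigl\|\Xi^+-\Xi^-+i[F,J]\bigr\|_{\HS}\leq CT\nu_x\,\tilde a_x(F).
$$
Let $\Xi_x:=\E[\xi_{0,j_x,x}\,\Xi\,|\,\cG]=\frac12\E[\Xi^+-\Xi^-\,|\,\cG]$. Taking conditional expectations, we arrive at
\begin{equation}\label{onesite}
\|[F,C_x]\|_{\HS}\leq2\|\Xi_x\|_{\HS}/\nu_x+CT\,\tilde a_x(F).
\end{equation}

\smallskip\noindent
\textbf{Step III: Summing over sites.}
The sum $\hat a:=\sum_xe^{-|x|/2}a_x(F)$ is finite, because $a_x(F)$ is bounded in $x$. It satisfies $\tilde a_0(F)\leq\hat a$ and $\sum_xe^{-|x|/2}\tilde a_x(F)\leq C\hat a$. Lemma \ref{algebra} and \eqref{onesite} give
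$$
\hat a\leq C_1\sum_xe^{-|x|/2}\|\Xi_x\|_{\HS}/\nu_x+C_1T\hat a,
$$
where $C_1\geq1$ depends only on $d$. We choose $T=1/(2C_1)$ and absorb the last term. Since $\nu_x\geq c\kappa\lambda j_x^{-6}$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{pointwise}
\tilde a_0(F)^2\leq\frac{C}{(\kappa\lambda)^2}\Bigl(\sum_xe^{-|x|/2}j_x^{12}\Bigr)\Bigl(\sum_xe^{-|x|/2}\|\Xi_x\|_{\HS}^2\Bigr).
\end{equation}
Given $\cG$, the signs $\xi_{0,j_x,x}$, $x\in\Z^d$, are centered and orthonormal. Covariance and Bessel's inequality give
$$
\E\|\Xi_0\|_{\HS}^2=\sum_{x,y}\E|\Xi_x(y,0)|^2\leq\bigl\|\Xi-\E[\Xi\,|\,\cG]\bigr\|_2^2.
$$
So \eqref{pointwise} implies \eqref{coer1}, with $w_x^2\circ\theta$ equal to a large multiple of $\sum_ue^{-|u-x|/2}j_u^{12}$. This field is tame by Lemma \ref{tame}.
\end{proof}

\section{Convergence of $m_\eta$}\label{secm}

\begin{prop}\label{propm}
The limits \eqref{KV} hold. Moreover $c\kappa\lambda|k|\leq\|m\|_2\leq C\lambda^{-1}|k|$, with constants $c,C>0$ that do not depend on $\kappa$, $\lambda$ and $k$.
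\end{prop}

We first express the conservation of probability as an integration by parts.

\begin{lem}\label{flux}
There are summable weights $p(u)\geq0$, depending only on $d$, with the following property. If $g\in\cM$ is diagonal, $N\in\cM$ has zero diagonal and $0\leq s\leq T$, then
$$
|\tau(g\,U_{s,0}^*NU_{s,0})|\leq\sum_up(u)\,\E\bigl[a_u(g)\,\|N\delta_0\|\bigr].
$$
\end{lem}
\begin{proof}
As $\tau(gN)=0$, the trace on the left equals $\tau([U_{s,0},g]U_{s,0}^*N)$. Its modulus is at most $\E[\|[U_{s,0},g]^*\delta_0\|\,\|N\delta_0\|]$. By \eqref{local},
$$
\|[U_{s,0},g]^*\delta_0\|\leq\sum_ye^{A}(0,y)\,|g(y)-g(0)|.
$$
Now bound $|g(y)-g(0)|$ by the sum of $a_u(g)$ along a fixed geodesic from $0$ to $y$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propm}]\ \\
\textbf{Step I: Energy bound.}
Let $G\in\cM_0$. Then $\tau(bG)=\tau(YG^{\rm o})+\tau(YG^{\rm d})$. The first term is at most $\|Y\|\,\E a_0(G)$ in modulus. To the second we apply Lemma \ref{flux} and \eqref{Y}. Together with \eqref{coer2}, this gives
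$$
|\tau(bG)|\leq C\kappa|k|\,\E a_0(G)\leq C\lambda^{-1}|k|\,\|\nabla G\|_2.
$$
Pairing \eqref{resolvent} with $f_\eta$ and using \eqref{dirichlet}, we get $\eta\|f_\eta\|_2^2+\frac12\|\nabla f_\eta\|_2^2=\tau(bf_\eta)$. Hence
\begin{equation}\label{energy}
\sqrt\eta\,\|f_\eta\|_2+\|\nabla f_\eta\|_2\leq C\lambda^{-1}|k|.
\end{equation}
This bounds $\|m_\eta\|_2$ from above as claimed. For the lower bound, stationarity gives $\E f_\eta(y,y)=\E f_\eta(0,0)$. By \eqref{coer1} and \eqref{meta},
$$
|k|\leq\sum_{y\sim0}|k\cdot y|\leq\E a_0(Q+f_\eta)\leq(\kappa\lambda)^{-1}\|w_0\|_{L^2(\mathbb P)}\|m_\eta\|_2.
$$
It remains to prove \eqref{KV}. From now on constants may depend on $\kappa$, $\lambda$ and $k$.

\smallskip\noindent
\textbf{Step II: A dual bound.}
We show that, uniformly in $\eta\leq1$,
\begin{equation}\label{dual}
|\tau(\eta f_\eta G)|\leq C\|\nabla G\|_2\qquad\text{for all }G\in\cM_0.
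\end{equation}
Write $f=f_\eta$ and $R=\lceil\eta^{-1/4}\rceil$, and let $g:=\Av_R(G^{\rm d})$. We treat $G-g$ and $g$ separately.

Summing along geodesics gives $\|(G-g)\delta_0\|\leq\sum_uc_ua_u(G)$, with deterministic $c_u\geq0$ of sum at most $CR$. By \eqref{coer2},
$$
|\tau(f(G-g))|\leq CR\,\|\nabla G\|_2\sup_u\bigl(\E[w_u^2\|f\delta_0\|^2]\bigr)^{1/2}.
$$
We use $w_u^2\leq\eta^{-1/2}+\eta^{1/2}w_u^4$, together with $\|f\|_2^2\leq C/\eta$ and $\|f\|\leq C/\eta$. The last expectation is then at most $C\eta^{-3/2}$. Thus $\eta|\tau(f(G-g))|\leq C\|\nabla G\|_2$.

For the term with $g$, let $F=f\circ\theta$ and $r:=(1+\eta)f-F$. Then $\eta f=\sum_{j\geq0}\eta(1+\eta)^{-j-1}r\circ\theta^j$, and the coefficients sum to $1$. So it suffices to bound $\tau(g\,(r\circ\theta^j))$ uniformly in $j$. By \eqref{resolvent} and \eqref{current},
$$
r=\E\Bigl[U^*F^{\rm o}U-F^{\rm o}+i\kappa\int_0^TU_{s,0}^*[A,Q+F^{\rm d}]U_{s,0}\,\dd s\;\Big|\;\cG\Bigr].
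$$
Let $\beta_x:=(1+a_x(f))\circ\theta^{j+1}$. We apply Lemma \ref{flux} to $g\circ\theta^{-j}$ and shift back in time. Then we use $a_u(g)\leq\Av_R(a(G))_u$ and move the average onto $\beta$ by stationarity. This gives
\begin{align*}
|\tau(g\,(r\circ\theta^j))|&\leq C\sum_up(u)\,\E\bigl[a_u(G)\,(\Av_R\beta)_0\bigr]\\
&\leq C\|\nabla G\|_2\sup_u\bigl(\E[w_u^2\,(\Av_R\beta)_0^2]\bigr)^{1/2}.
\end{align*}
Write $\beta=w'e$, where $w'=w\circ\theta^{j+1}$. We have $\E e_0^2\leq C$ by \eqref{coer2} and \eqref{energy}, and $e\leq C/\eta$. Let $L$ be the tameness constant of $w$ for $p=2$. Then
\begin{gather*}
(\Av_R\beta)^2\leq\Av_R(w'^2)\Av_R(e^2)\leq L\Av_R(e^2)+C\eta^{-2}\bigl(\Av_R(w'^2)-L\bigr)_+,\\
\E[w_u^2\Av_R(e^2)_0]=\E[\Av_R(w^2)_u\,e_0^2]\leq L\,\E e_0^2+C\eta^{-2}\,\E\bigl(\Av_R(w^2)_u-L\bigr)_+.
\end{gather*}
By tameness, both positive parts have $L^2(\mathbb P)$ norm at most $CR^{-8}\leq C\eta^2$. So $\E[w_u^2(\Av_R\beta)_0^2]\leq C$, and \eqref{dual} follows. Only averages in space were used, which is why no mixing in time is needed.

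\smallskip\noindent
\textbf{Step III: Strong convergence.}
The passage from \eqref{dual} to \eqref{KV} is a known argument \cite[Chapter 2]{KLO}, which we include. By \eqref{dual} there is a bounded family $z_\eta$ in the $L^2$ closure of $\nabla\cM_0$ such that $\langle\eta f_\eta,G\rangle=\langle z_\eta,\nabla G\rangle$ for $G\in\cM_0$. As $\|\eta f_\eta\|_2\to0$, we have $z_\eta\to0$ weakly. Given $\delta>0$, Mazur's lemma provides a finite convex combination with $\|\sum_ic_iz_{\eta_i}\|_2\leq\delta$.

Let $\bar f=\sum_ic_if_{\eta_i}$ and $h=f_\eta-\bar f$. By \eqref{resolvent},
$$
\eta h+(1-P)h=\sum_ic_i\eta_if_{\eta_i}-\eta\bar f.
$$
Pairing with $h$ gives $\eta\|h\|_2^2+\frac12\|\nabla h\|_2^2\leq\delta\|\nabla h\|_2+\eta\|\bar f\|_2\|h\|_2$, and therefore
$$
\tfrac12\eta\|f_\eta-\bar f\|_2^2+\tfrac14\|\nabla f_\eta-\nabla\bar f\|_2^2\leq\delta^2+\tfrac12\eta\|\bar f\|_2^2.
$$
Let $\eta\downarrow0$ and then $\delta\downarrow0$. We find that $\eta\|f_\eta\|_2^2\to0$ and that $\nabla f_\eta$ is Cauchy in $L^2$. In view of \eqref{meta}, this proves \eqref{KV}.
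\end{proof}

\section{Convergence of $V_{1,\varepsilon}$}\label{secV1}

This term carries the fluctuations of the position distribution. It is small because the wave function does not concentrate on a few sites.

\begin{prop}\label{propV1}
For all $x,y\in\Z^d$, $\E|V_{1,\varepsilon}(x,y)|^2\to0$ as $\varepsilon\downarrow0$.
\end{prop}

\begin{lem}\label{ipr}
As $n\to\infty$, $\frac1n\sum_{j<n}\E\|U_j\delta_0\|_{\ell^4}^4\to0$.
\end{lem}
\begin{proof}
We work on $\ell^2(\Z^d)\otimes\ell^2(\Z^d)$, with basis $\delta_{x,y}$. Consider bounded random operators $F$ that are covariant under simultaneous shifts of both particles, and for which $\E\sum_y\|F\delta_{0,y}\|^2$ is finite. This quantity is the square of a Hilbert norm. By covariance it is the same for $F$ and $F^*$. Hence
$$
\alpha_2F:=(U\otimes U)^*(F\circ\theta)(U\otimes U)
$$
is an isometry, and $P_2F:=\E[\alpha_2F\,|\,\cG]$ is a contraction. The projection $\Pi:=\sum_x\Pi_x\otimes\Pi_x$ has norm $1$, and
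$$
\E\|U_j\delta_0\|_{\ell^4}^4=\E\langle\delta_{0,0},(P_2^j\Pi)\delta_{0,0}\rangle.
$$
By the mean ergodic theorem, the Ces\`aro averages of $P_2^j\Pi$ converge to a $\cG$-measurable $F$ of finite norm, with $0\leq F\leq1$ and $P_2F=F$. The conditional expectation does not decrease the norm of $\alpha_2F$, so $\alpha_2F=F$ almost surely. We must show that $\langle\delta_{0,0},F\delta_{0,0}\rangle=0$.

Fix $x$ and $j$, and let the superscript $\pm$ now refer to the sign $\xi_{0,j,x}$. Define $\phi$ and $\nu_x$ as in Section \ref{rate}, with $j$ in place of $j_x$. The identity $\alpha_2F=F$ holds almost surely for both values of the sign. So $F$ commutes with $O_j\otimes O_j$, where
$$
O_j:=(\tilde U^-)^*\tilde U^+=1-i\kappa\int_{I_j}(\tilde U^-_{s,0})^*(A_s^+-A_s^-)\tilde U^+_{s,0}\,\dd s.
$$
As $j\to\infty$, the intervals $I_j$ shrink to $0$, where the phases vanish and the propagators are the identity. The computation \eqref{Jentry} shows that $(O_j-1)/\nu_x\to L_x:=[\Pi_x,A]$ in norm.

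Let $\mathfrak g$ be the Lie algebra of bounded operators $L$ such that $F$ commutes with $L\otimes1+1\otimes L$. We have shown that almost surely $L_x\in\mathfrak g$ for all $x$. Put $M_{xz}:=E_{xz}-E_{zx}$. For $z=x+2e_1$ one has $L_xL_z=-E_{xz}$ and $L_zL_x=-E_{zx}$, so $M_{xz}\in\mathfrak g$. Since $[M_{0y},M_{yz}]=M_{0z}$ for distinct $0,y,z$, we get $M_{0y}\in\mathfrak g$ for all $y=2le_1$, $l\geq1$.

The operator $M_{0y}\otimes1+1\otimes M_{0y}$ has norm at most $2$, and it maps $\delta_{0,y}$ to $\delta_{0,0}-\delta_{y,y}$. Therefore
$$
\|F\delta_{0,0}-F\delta_{y,y}\|\leq2\|F\delta_{0,y}\|.
$$
As $l\to\infty$, the right side tends to zero almost surely, because $\sum_y\|F\delta_{0,y}\|^2<\infty$. Also $F\delta_{y,y}\to0$ weakly. Hence $F\delta_{0,0}=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propV1}]
Given $\delta>0$, choose $\ell$ and a covariant $m'$ with $\|m-m'\|_2\leq\delta$ and the following properties. The entries $m'(u,z)$ are bounded, vanish for $|u-z|>\ell$, and have mean zero given $\cG$. Apart from $\cG$, they depend only on the signs of block $0$ at sites within distance $\ell$ of $u$. Such an $m'$ is obtained by approximating finitely many entries $m(0,z)$ in $L^2(\mathbb P)$, centering them, and extending by covariance.

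By orthogonality, replacing $m$ by $m'$ changes $V_{1,\varepsilon}(x,y)$ by at most $\delta/\sqrt T$ in $L^2(\mathbb P)$. We have
$$
\alpha^j(m'e^{i\varepsilon Q})(x,y)=\sum_u\overline{U_j(u,x)}\sum_{|z-u|\leq\ell}\bigl(m'(u,z)\circ\theta^j\bigr)e^{i\varepsilon k\cdot z}U_j(z,y).
$$
Given $\cF_j$, the terms of the sum over $u$ are centered, and they are independent at distances larger than $2\ell$. So the second moment of this expression is at most
$$
C_\delta\,\E\bigl[\|U_j\delta_x\|_{\ell^4}^2\|U_j\delta_y\|_{\ell^4}^2\bigr]\leq C_\delta\,\E\|U_j\delta_0\|_{\ell^4}^4.
$$
Different values of $j$ give orthogonal terms. Lemma \ref{ipr} now shows that $\limsup\E|V_{1,\varepsilon}(x,y)|^2\leq\delta^2/T$, and $\delta$ is arbitrary.
\end{proof}

\section{Convergence of $V_{2,\varepsilon}$}\label{secV2}

\begin{prop}\label{propV2}
As $n\to\infty$, $\frac1n\sum_{j<n}\alpha^j(m^2)\to\sigma^2$ in $L^1$. As $\varepsilon\downarrow0$, $\|V_{2,\varepsilon}\|_1\to0$.
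\end{prop}
\begin{proof}\ \\
\textbf{Step I: Ergodicity.}
Let $G\in\cM$ be $\cF_1$-measurable with $\tau(G)=0$, and put $\bar G=\E[G\,|\,\cG]$. The Ces\`aro averages of $P^j\bar G$ are bounded in operator norm. They converge in $L^2$ to some $F\in\cM_0$ with $PF=F$ and $\tau(F)=0$. By \eqref{dirichlet} and \eqref{coer2}, $a_x(F)=0$ for all $x$. So $F$ is a random scalar that is invariant under spatial shifts. By ergodicity it is constant, and hence zero.

By \eqref{tower}, $\langle G,\alpha^jG\rangle=\langle G,\alpha P^{j-1}\bar G\rangle$ for $j\geq1$. The Ces\`aro averages of these numbers therefore tend to zero. By the mean ergodic theorem, their limit is the squared norm of the $L^2$ limit of $\frac1n\sum_{j<n}\alpha^jG$. So that limit is zero.

We apply this to $G=m_\eta^2-\tau(m_\eta^2)$. Since $m_\eta^2\to m^2$ in $L^1$, the first assertion follows.

\smallskip\noindent
\textbf{Step II: Summation by blocks.}
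Let $\mu=m^2-\sigma^2$ and $Z_j=q^{n-1-j}\alpha^j(e^{i\varepsilon Q})$, so that $V_{2,\varepsilon}=\varepsilon^2\sum_{j<n}\alpha^j(\mu)Z_j$. We have $\|Z_j\|\leq1$, and $\|Z_{j+1}-Z_j\|\leq C\varepsilon$ by \eqref{duhamel}. Cut the sum into groups of $\ell$ consecutive terms, and freeze $Z_j$ within each group. This gives
$$
\|V_{2,\varepsilon}\|_1\leq\frac1T\Bigl\|\frac1\ell\sum_{j<\ell}\alpha^j\mu\Bigr\|_1+C\ell\varepsilon\|\mu\|_1.
$$
Let $\varepsilon\downarrow0$ and then $\ell\to\infty$.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Strong noise}\label{secstrong}

We now prove Theorem \ref{strong}. The substitution $t\mapsto\lambda^{-1/H}t$ makes the noise a standard fBM field $W^*$, and it multiplies the hopping, the potential $v$ and the matrix $D$ by $\lambda^{-1/H}$. After renaming $\kappa$ and $v$, we have to prove the following.

\begin{prop}\label{smallhop}
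If $\Theta(t,x)=W^*(t,x)+\kappa tv(x)$, then $\kappa^{-2}D\to4\Gamma(1+\frac1{2H})\,\mathrm{Id}$ as $\kappa\downarrow0$.
\end{prop}

Write $W^*=(W+W')/\sqrt2$, where $W'$ is an independent copy of $W$. We apply the previous sections with $\lambda=1/\sqrt2$ and $B=W'/\sqrt2+\kappa tv$. Then $\cG=\sigma(v,W',W^0,|\zeta|)$. By Step I of the proof of Proposition \ref{coercive}, the moments of $w$ are bounded uniformly in $\kappa\leq1$. Constants below do not depend on $\kappa$.

For $G\in\cM$ define
$$
\mathfrak s(G):=\limsup_{n\to\infty}n^{-1/2}\Bigl\|\sum_{j<n}\alpha^jG\Bigr\|_2.
$$
This functional is subadditive and homogeneous, and it vanishes on $\nabla\cM$. By \eqref{martapprox}, $\mathfrak s(Y)^2=T\,k\cdot Dk$.

We say that a random matrix $G_0$ is a \emph{density} of $G$ if $|G_0|_0$ is bounded, $\Tr G_0=0$, and $G$ is the sum of the covariant translates of $G_0$. Subtracting a deterministic, finitely supported, diagonal matrix of trace zero from $G_0$ does not change $G$.

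\begin{lem}\label{variance}
If $G\in\cM$ is self-adjoint and $\cF_\ell$-measurable and has a density $G_0$, then
$$
\mathfrak s(G)\leq\ell\|G\|_2+C\kappa^{-1}\bigl\||G_0|_0\bigr\|_{L^4(\mathbb P)}.
$$
\end{lem}
\begin{proof}
Let $\bar G=\E[G\,|\,\cG]$. Then $G-\bar G$ is the sum over $i<\ell$ of $\E[G\,|\,\cF_{i+1}]-\E[G\,|\,\cF_i]$. By \eqref{tower}, the images of each of these terms under the powers of $\alpha$ are orthogonal. So $\mathfrak s(G-\bar G)\leq\ell\|G\|_2$.

For $F\in\cM_0$, covariance gives $\tau(\bar GF)=\E\Tr\bigl(G_0(F-F(0,0))\bigr)$. By \eqref{geodesic}, \eqref{coer2} and H\"older's inequality,
$$
|\tau(\bar GF)|\leq\E\bigl[|G_0|_0\,\tilde a_0(F)\bigr]\leq\delta\|\nabla F\|_2,\qquad \delta:=C\kappa^{-1}\bigl\||G_0|_0\bigr\|_{L^4(\mathbb P)}.
$$
Solve $(1+\eta)f-Pf=\bar G$ with $\eta=1/n$. As in \eqref{energy}, $\|\nabla f\|_2\leq2\delta$ and $\|f\|_2\leq\delta\sqrt n$. Now $\bar G=(\alpha f-Pf)-\nabla f+\eta f$, and the first term is a martingale increment. Hence $\|\sum_{j<n}\alpha^j\bar G\|_2\leq5\delta\sqrt n$.
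\end{proof}

\begin{proof}[Proof of Proposition \ref{smallhop}]\ \\
\textbf{Step I: The leading term.}
Let $\alpha_0G:=e^{iW^*(T)}(G\circ\theta)e^{-iW^*(T)}$, which is $\alpha$ at $\kappa=0$. Put
$$
J_s:=e^{iW^*(s)}\,i[A,Q]\,e^{-iW^*(s)},\qquad J:=\int_0^TJ_s\,\dd s.
$$
Then $\sum_{j<n}\alpha_0^jJ=\int_0^{nT}J_s\,\dd s$ and $\tau(J_sJ_r)=2(k\cdot k)e^{-|s-r|^{2H}}$. Therefore
\begin{equation}\label{golden}
\lim_{n\to\infty}\frac1n\Bigl\|\sum_{j<n}\alpha_0^jJ\Bigr\|_2^2=4T\,\Gamma\Bigl(1+\frac1{2H}\Bigr)\,k\cdot k.
\end{equation}

Let $\mathcal H_n$ be defined like $\cF_n$, except that it contains $W'(t)$ only for $t\leq nT$. The identity \eqref{tower} also holds for this filtration, for both $\alpha$ and $\alpha_0$. By the moving average representation of fBM \cite{MVN}, the conditional variance of $W'(s,x)$ given $W'$ on $(-\infty,0]$ is at least $cs^{2H}$. So the entries of $\E[J_s\,|\,\mathcal H_0]$ are bounded by $Ce^{-cs^{2H}}$, and
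$$
h:=\int_0^\infty\E[J_s\,|\,\mathcal H_0]\,\dd s=\sum_{j\geq0}\E[\alpha_0^jJ\,|\,\mathcal H_0]
$$
is a bounded element of $\cM_0$ supported on nearest-neighbor pairs. It depends neither on $v$ nor on $\kappa$.

The operator $M:=J+\alpha_0h-h$ is $\mathcal H_1$-measurable, and $\E[M\,|\,\mathcal H_0]=0$. Thus the $\alpha_0^jM$ are orthogonal, and $\|M\|_2^2$ equals the limit \eqref{golden}. The $\alpha^jM$ are orthogonal too, so $\mathfrak s(M)=\|M\|_2$. Now write
$$
Y=\kappa M-\kappa\nabla h+\kappa^2Y',\qquad \kappa^2Y':=Y-\kappa J+\kappa(\alpha h-\alpha_0h).
$$
It remains to show that $\kappa\,\mathfrak s(Y')\to0$.

\smallskip\noindent
\textbf{Step II: The remainder.}
The operator $Y'$ is self-adjoint and $\cF_1$-measurable. It has the density
$$
Y'_0=\frac1\kappa\int_0^T\bigl(U_{s,0}^*\Pi_0\,i[A,Q]U_{s,0}-\Pi_0J_s\bigr)\dd s+\frac1\kappa(\alpha-\alpha_0)(\Pi_0h),
$$
whose trace vanishes because $[A,Q]$ and $h$ have zero diagonal. Let $K_s:=\int_0^se^{iW^*(r)}(A+v)e^{-iW^*(r)}\dd r$. On bounded time intervals, the Dyson series gives $U_{s,0}=e^{-iW^*(s)}(1-i\kappa K_s+O(\kappa^2))$ in the norm $\tn\cdot$, with a deterministic error bound. Hence $|Y'_0-Z|_0\leq C\kappa$, where
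$$
Z:=i\int_0^T[K_s,\Pi_0J_s]\,\dd s+i[K_T,\alpha_0(\Pi_0h)].
$$
The matrix $Z$ is bounded, has trace zero, and is supported on $\{|y|\leq2\}$. Its diagonal does not depend on $v$, since a commutator with $v$ has zero diagonal.

We claim that $Z^{(\ell)}:=\frac1\ell\sum_{j<\ell}\alpha_0^jZ$ converges entrywise in $L^2(\mathbb P)$ to a deterministic diagonal matrix $Z^\infty$. On diagonal entries $\alpha_0$ acts as $\theta$. The Gaussian system $(W',W^0,\zeta)$ is mixing under $\theta$, because the correlations of its increments tend to zero. So these entries converge to their means.

On the entry $(y,z)$ with $y\neq z$, $\alpha_0^j$ acts as the unitary map
$$
\chi\longmapsto e^{i(W^*(jT,y)-W^*(jT,z))}\,\chi\circ\theta^j.
$$
Consider functions $\chi'e^{i\Phi}$, where $\Phi$ is in the Gaussian space of $W'$ and $\chi'$ is a bounded function of the other variables. They span a dense subspace of $L^2(\mathbb P)$. In a matrix element of the map between two such functions, integrate out $W'$. This produces the factor $\exp(-\frac12\var\Psi_j)$, where $\Psi_j$ is Gaussian with standard deviation at least $(jT)^H-C$. So these maps tend weakly to zero, and the mean ergodic theorem proves the claim. As the entries are bounded, the convergence also holds in $L^4(\mathbb P)$. Note that $\Tr Z^\infty=0$.

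Finally let $G:=\frac1\ell\sum_{j<\ell}\alpha^jY'$. It is $\cF_\ell$-measurable and satisfies $\|G\|_2\leq C$. Since $G-Y'\in\nabla\cM$, we have $\mathfrak s(G)=\mathfrak s(Y')$. It has the density $\frac1\ell\sum_{j<\ell}\alpha^jY'_0-Z^\infty$, which is within $C_\ell\kappa$ of $Z^{(\ell)}-Z^\infty$ in the norm $|\cdot|_0$. By Lemma \ref{variance},
$$
\limsup_{\kappa\downarrow0}\kappa\,\mathfrak s(Y')\leq C\bigl\||Z^{(\ell)}-Z^\infty|_0\bigr\|_{L^4(\mathbb P)}.
$$
The right side tends to zero as $\ell\to\infty$. Thus $\kappa^{-2}T\,k\cdot Dk\to\|M\|_2^2$, and \eqref{golden} completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALP}
A. Amir, Y. Lahini and H. B. Perets.
Classical diffusion of a quantum particle in a noisy environment.
{\em Phys. Rev. E}, 79:050105, 2009.

\bibitem{BES}
J. Bellissard, A. van Elst and H. Schulz-Baldes.
The noncommutative geometry of the quantum Hall effect.
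{\em J. Math. Phys.}, 35:5373--5451, 1994.

\bibitem{BR}
M. Biskup and P.-F. Rodriguez.
Limit theory for random walks in degenerate time-dependent random environments.
{\em J. Funct. Anal.}, 274:985--1046, 2018.

\bibitem{CHRSS}
Ph. Combe, R. H{\o}egh-Krohn, R. Rodriguez, M. Sirugue and M. Sirugue-Collin.
Poisson processes on groups and Feynman path integrals.
{\em Comm. Math. Phys.}, 77:269--288, 1980.

\bibitem{DK}
W. De Roeck and A. Kupiainen.
Diffusion for a quantum particle coupled to phonons in $d\geq3$.
{\em Comm. Math. Phys.}, 323:889--973, 2013.

\bibitem{KM}
K. Kalbasi and T. S. Mountford.
Feynman--Kac representation for the parabolic Anderson model driven by fractional noise.
{\em J. Funct. Anal.}, 269:1234--1263, 2015.

\bibitem{KS}
Y. Kang and J. Schenker.
Diffusion of wave packets in a Markov random potential.
{\em J. Stat. Phys.}, 134:1005--1022, 2009.

\bibitem{KV}
C. Kipnis and S. R. S. Varadhan.
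Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions.
{\em Comm. Math. Phys.}, 104:1--19, 1986.

\bibitem{KLO}
T. Komorowski, C. Landim and S. Olla.
{\em Fluctuations in Markov processes}.
Springer, Heidelberg, 2012.

\bibitem{LOY}
C. Landim, S. Olla and H.-T. Yau.
Convection-diffusion equation with space-time ergodic random flow.
{\em Probab. Theory Related Fields}, 112:203--220, 1998.

\bibitem{LT}
M. Ledoux and M. Talagrand.
{\em Probability in Banach spaces}.
Springer, Berlin, 1991.

\bibitem{MVN}
B. B. Mandelbrot and J. W. Van Ness.
Fractional Brownian motions, fractional noises and applications.
{\em SIAM Rev.}, 10:422--437, 1968.

\bibitem{MS}
C. Musselman and J. Schenker.
Diffusive scaling for all moments of the Markov Anderson model.
{\em Markov Process. Related Fields}, 21, 2015.

\bibitem{Nelson}
E. Nelson.
Notes on non-commutative integration.
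{\em J. Funct. Anal.}, 15:103--116, 1974.

\bibitem{OE}
A. A. Ovchinnikov and N. S. Erikhman.
Motion of a quantum particle in a stochastic medium.
{\em Sov. Phys. JETP}, 40:733--737, 1975.

\bibitem{Pillet}
C.-A. Pillet.
Some results on the quantum dynamics of a particle in a Markovian potential.
{\em Comm. Math. Phys.}, 102:237--254, 1985.

\bibitem{S}
J. Schenker.
Diffusion in the mean for an ergodic Schr\"odinger equation perturbed by a fluctuating potential.
{\em Comm. Math. Phys.}, 339:859--901, 2015. arXiv:1406.4932.

\bibitem{STZ}
J. Schenker, F. Z. Tilocco and S. Zhang.
Diffusion in the mean for a periodic Schr\"odinger equation perturbed by a fluctuating potential.
{\em Comm. Math. Phys.}, 377, 2020. arXiv:1901.06598.

\bibitem{Tch}
S. Tcheremchantsev.
Markovian Anderson model: bounds for the rate of propagation.
{\em Comm. Math. Phys.}, 187:441--469, 1997.

\end{thebibliography}
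\end{document}
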